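\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\title[Upscaling of linear elasticity]{An effective tensor of algebraic accuracy for linear elasticity with arbitrary microstructure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{assump}{Assumptions}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sym}{sym}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sy}{\mathbb{S}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dx}{\,\mathrm{d}x}

\begin{document}

\begin{abstract}
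We prove that every elastic medium with bounded, uniformly elliptic coefficients can be replaced by an elastic medium that is piecewise constant on a grid of size $H$, with an error of order $H^\gamma$. No periodicity, randomness, scale separation or regularity is assumed. The effective tensor is symmetric, elliptic, locally determined and independent of the loads. The estimate holds in the $L_2$-norm and, after a local reconstruction, in the $H^1$-norm, uniformly in a constant Lam\'e parameter $\lambda$. As a consequence, standard piecewise affine finite elements with suitable element tensors converge with an algebraic order for arbitrary microstructures, without locking.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns linear elasticity in materials whose stiffness varies on many length scales at once, such as composites, bone or rock. All that we assume about the variations is an upper and a lower bound.

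For such coefficients, finite element methods can converge arbitrarily slowly \cite{BO00}. One remedy is to change the basis functions, as in spectral generalized finite elements \cite{BL11} and the localized orthogonal decomposition (LOD) \cite{MP14}. Henning and Persson \cite{HP16} developed the LOD for elasticity and showed that it reduces Poisson locking. Later work treats super-localization for elasticity \cite{BGMP25}, heterogeneous Stokes flow \cite{HL24}, and sharp rates of local approximation \cite{HMP26}. Methods of this kind are accurate for arbitrary coefficients. Their coarse model, however, is no longer an elastic medium. It couples unknowns across many elements, or it carries additional unknowns.

The older remedy, called \emph{upscaling}, keeps the equations and the finite elements and changes only the coefficient. It is widely used in mechanics and in seismology, also where there is no separation of scales \cite{CGM10}. This raises a basic question. Does every microstructure have an effective elasticity tensor on a coarse grid, and how accurate can that tensor be?

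The compactness theorem of homogenization \cite{Sp68,MT97,FM86} implies that the smallest attainable error tends to zero with the grid size, but it gives no rate. Rates are known under structural assumptions, such as periodicity or quantified ergodicity \cite{AKM19}. Two lines of work come closest to the general question. For scalar equations, Owhadi and Zhang \cite{OZ07} construct coarse models from harmonic coordinates under a Cordes-type condition; see also \cite{DDO13}. These coordinates can degenerate in three dimensions \cite{BMN04}. Gallistl and Peterseim \cite{GP17} compress the LOD to a piecewise constant coefficient, and their error bound is small when the computed coefficient passes an a posteriori test. We are not aware of an unconditional rate for elasticity, or for scalar equations in three dimensions.

In this work we prove an unconditional algebraic rate. For every bounded, uniformly elliptic tensor $A$ and every dyadic $H$ we construct a symmetric, uniformly elliptic tensor $A_H$, constant on the cubes of a grid of size $H$, such that the displacements $u$ and $u^H$ of the two media satisfy
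\[
\|u-u^H\|_{L_2(\Omega)}+\|u-Ru^H\|_{H^1(\Omega)}\le CH^\gamma\|f\|_{L_2(\Omega)}
\]
for all body forces $f$. Here $R$ is a local reconstruction, and $C$ and $\gamma>0$ do not depend on the variations of $A$. The value of $A_H$ at a point depends only on $A$ in a cell of size about $H^{1/2}$. An algebraic rate is the best possible kind of rate, although we do not determine the optimal exponent.

The result also addresses locking. An arbitrarily large constant Lam\'e parameter $\lambda$ may be added to the material without affecting $C$ or $\gamma$. We deduce that ordinary $P1$ elements, with one suitable tensor per element, converge with an algebraic order uniformly in the microstructure and in $\lambda$.

The usual effective tensor of a cube is its apparent tensor \cite{Hu90}. It leaves a resonance error of order one if the material varies on the scale of the cube \cite{HW97}. We remove this error by turning suitable cubes into neutral inclusions, a classical notion in the theory of composites \cite[Chapter 7]{Mi02}. Three facts make this possible. First, up to an algebraic error, only a bounded number of fields reach a small cube from far away. This is a variant of the dimension bounds in \cite{CM97,LW00}, and our proof uses the determinant argument of \cite{LW00,HMP26}. Second, these fields are nearly homogeneous on many subcubes, which we detect by a concave functional, in the manner of Bellman function arguments. Third, on such a subcube there is a constant symmetric tensor that leaves their energies unchanged. Each replacement disturbs the fields in the neighboring cubes. The main new step is an ordering of the replacements that nevertheless covers all but an algebraically small volume and preserves ellipticity.

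Section~\ref{sec:problem} sets up the problem and Section~\ref{sec:num} states the error estimates. Section~\ref{sec:loc} constructs the effective tensor on one cell. The error estimates are proved in Section~\ref{sec:error}.

\section{Problem formulation}\label{sec:problem}

Let $d\in\{2,3\}$ and let $\Sy$ be the space of symmetric $d\times d$ matrices, with inner product $E:E'$ and identity matrix $I$. A \emph{tensor} is a symmetric linear map on $\Sy$. Tensors are ordered as quadratic forms, and a number stands for that multiple of the identity map. For $0<\alpha\le\beta$, let $\M(\alpha,\beta)$ be the set of tensors $A$ with $\alpha\le A\le\beta$.

We write $(\cdot,\cdot)_U$ and $\|\cdot\|_U$ for the inner product and the norm of $L_2(U)$, and $\av{\cdot}_U$ for the mean value over $U$. Cubes are open and parallel to the axes. Partitions into cubes are understood up to null sets.

The body occupies a domain $\Omega\subset\R^d$. It is clamped on $\Gamma_D\subset\partial\Omega$, and $\Gamma_N:=\partial\Omega\setminus\Gamma_D$. Let
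\[
V:=\{v\in H^1(\Omega,\R^d): v=0\text{ on }\Gamma_D\},\qquad \eps(v):=\sym\nabla v,
\]
and, for a field of tensors $A$,
\[
\B_A(u,v):=(A\eps(u),\eps(v))_\Omega+\lambda(\nabla\cdot u,\nabla\cdot v)_\Omega .
\]
The displacement $u\in V$ under a body force $f$ and a traction $f_N$ is given by
\begin{equation}\label{weak}
\B_A(u,v)=F(v):=(f,v)_\Omega+(f_N,v)_{\Gamma_N},\qquad\forall v\in V.
\end{equation}

\begin{assump}\leavevmode
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} $A:\Omega\to\M(\alpha,\beta)$ is measurable, and $\lambda\ge0$ is a constant.
\item\label{A2} $f\in L_2(\Omega,\R^d)$ and $f_N\in L_2(\Gamma_N,\R^d)$. We set $\|F\|:=\|f\|_\Omega+\|f_N\|_{\Gamma_N}$.
\item\label{A3} $\Omega$ is a bounded, connected, polyhedral Lipschitz domain, and $\Gamma_D$ is a nonempty union of closed boundary faces of a triangulation of $\Omega$.
\end{enumerate}
\end{assump}

\begin{remark}
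For $\lambda=0$, \ref{A1} is the class of coefficients in \cite{HP16}. An isotropic material with Lam\'e coefficients $\mu(x)$ and $\lambda+\lambda_1(x)$ corresponds to $AE=2\mu E+\lambda_1(\tr E)I$. It becomes incompressible as $\lambda\to\infty$.
\end{remark}

The constants $c,C>0$ may depend on $d$, $\alpha$, $\beta$, $\Omega$ and $\Gamma_D$. They never depend on $\lambda$ or on the variations of a coefficient. Since we will modify $A$, we allow a margin in the bounds and call any measurable map into $\M(\alpha/4,4\beta)$ a \emph{medium}.

We use Korn's inequality $\|\nabla v\|\le C\|\eps(v)\|$ on $V$. On a cube $Q$ it holds, with a constant independent of $Q$, if $v\in H^1_0(Q,\R^d)$ or if $\av{\nabla v}_Q$ is symmetric. We also use Bogovski\u{\i}'s theorem \cite[Section III.3]{Ga11}: every $q\in L_s(Q)$ with mean zero, $1<s<\infty$, is the divergence of some $\psi\in W^{1,s}_0(Q,\R^d)$ with $\|\nabla\psi\|_{L_s(Q)}\le C_s\|q\|_{L_s(Q)}$. The same holds on $\Omega$. Hence for $v\in W^{1,s}(Q,\R^d)$ there is $v^\circ\in v+W^{1,s}_0(Q,\R^d)$ with
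\begin{equation}\label{bog}
\nabla\cdot v^\circ=\av{\nabla\cdot v}_Q,\qquad
\|\nabla(v^\circ-v)\|_{L_s(Q)}\le C_s\|\nabla\cdot v-\av{\nabla\cdot v}_Q\|_{L_s(Q)}.
\end{equation}

The only regularity available is higher integrability of Meyers type. We recall the argument to show that it is uniform in $\lambda$.

\begin{lemma}\label{meyers}
There is $p_0>2$ with the following property. Let $2\le p\le p_0$, let $a$ be a medium on $\Omega$, and let $G\in L_p(\Omega,\Sy)$. If $u\in V$ satisfies $\B_a(u,v)=F(v)+(G,\eps(v))_\Omega$ for all $v\in V$, then
\[
\|\nabla u\|_{L_p(\Omega)}\le C\big(\|F\|+\|G\|_{L_p(\Omega)}\big).
\]
Moreover, the solutions $u$ and $u'$ of \eqref{weak} for two parameters $\lambda\ge\lambda'\ge1$ satisfy $\|\nabla(u-u')\|_\Omega\le C\|F\|/\lambda'$.
\end{lemma}

\begin{proof}
Let $\lambda\ge1$ and $\pi:=\lambda\nabla\cdot u$. Let $P$ be $L_2(\Omega)$ if $\Gamma_N\neq\emptyset$, and its subspace of functions with mean zero otherwise. Then $(u,\pi)$ solves the problem on $V\times P$ with the symmetric form
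\begin{equation}\label{mixed}
(a\eps(u),\eps(v))_\Omega+(\pi,\nabla\cdot v)_\Omega+(\nabla\cdot u,q)_\Omega-\lambda^{-1}(\pi,q)_\Omega .
\end{equation}
The divergence maps $V$ onto $P$, so there is $v_\pi\in V$ with $\nabla\cdot v_\pi=\pi$ and $\|\nabla v_\pi\|_\Omega\le C\|\pi\|_\Omega$. Testing with $(v,q)=(u+cv_\pi,-\pi)$, for small $c$, shows that \eqref{mixed} is invertible uniformly in $a$ and $\lambda$. This gives the last assertion, since the forms for $\lambda$ and $\lambda'$ differ by at most $1/\lambda'$ in norm.

The form \eqref{mixed} is also uniformly bounded on the product of the $W^{1,p}\times L_p$ and $W^{1,p'}\times L_{p'}$ versions of $V\times P$. Under \ref{A3} these spaces and their duals form complex interpolation scales \cite{HJKR16}. By \v{S}ne\u{\i}berg's theorem \cite{Sn74}, an operator that is bounded between two such scales and invertible at an interior exponent is invertible at all nearby exponents. The neighborhood and the bound of the inverse depend only on the given norms. For $p$ close to $2$, the functional $F$ is bounded on $W^{1,p'}$, and the first assertion follows. For $\lambda<1$ the same argument applies directly to $\B_a$.
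\end{proof}

We fix $p>2$ such that Lemma~\ref{meyers} holds both on $\Omega$ and on the unit cube with a clamped boundary.

\section{Numerical approximation}\label{sec:num}

\subsection{Effective tensor}
Let $H=2^{-j}\le1$ and $\ell:=2^{-\lfloor j/2\rfloor}$, so that $H^{1/2}\le\ell\le(2H)^{1/2}$. The dyadic cubes of side $\ell$ that are contained in $\Omega$ are called \emph{cells}. The reconstruction $R=R_A:V\to V$ is defined as follows. Outside the cells $Rv=v$. On each cell $D$, the function $Rv\in v+H^1_0(D,\R^d)$ solves
\begin{equation}\label{recon}
\B_A(Rv,w)=0,\qquad\forall w\in H^1_0(D,\R^d).
\end{equation}
The following theorem is our main result.

\begin{theorem}\label{main}
There are $\gamma>0$ and $C$, depending only on $d$, $\alpha$, $\beta$, $\Omega$ and $\Gamma_D$, with the following property. For all $A$ and $\lambda$ as in \ref{A1} and all $H=2^{-j}\le 1$ there is a field
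\[
A_H:\Omega\to\M(\alpha/2,2\beta),
\]
constant in each dyadic cube of side $H$, such that for all loads the solution $u^H\in V$ of
\[
\B_{A_H}(u^H,v)=F(v),\qquad\forall v\in V,
\]
and the solution $u$ of \eqref{weak} satisfy
\begin{equation}\label{main-est}
\|u-u^H\|_{L_2(\Omega)}+\|u-Ru^H\|_{H^1(\Omega)}\le CH^\gamma\|F\|.
\end{equation}
On each cell $D$, the field $A_H$ is determined by $A|_D$, $\lambda$, $\alpha$, $\beta$ and $H$. Outside the cells it equals $\alpha$.
\end{theorem}

In particular, the two solution operators differ by at most $CH^\gamma$ as operators on $L_2(\Omega,\R^d)$. By the min-max principle, the same bound holds for the differences of all their eigenvalues.

\begin{remark}\label{sharp}
If $\alpha<\beta$, no choice of $A_H$ achieves an exponent larger than $2$. Take a dyadic cube $Q\subset\Omega$ of side $H$, and let $A=\alpha$ in one half of it and $A=\beta$ in the other. Let $\varphi_1$ and $\varphi_2$ be translates of a smooth, divergence-free function of width comparable to $H$, one supported in each half, with $\|\varphi_i\|_\Omega=1$. Then $\varphi_i$ solves \eqref{weak} with $f_N=0$ and $\|f\|_\Omega\le CH^{-2}$. If $A_H=b$ on $Q$, the corresponding $u^H$ satisfies
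\[
\big(u^H-\varphi_i,-\nabla\cdot(b\eps(\varphi_i))\big)_Q=\big((A-b)\eps(\varphi_i),\eps(\varphi_i)\big)_Q .
\]
The two right-hand sides differ by $(\beta-\alpha)\|\eps(\varphi_1)\|_Q^2\ge cH^{-2}$. Hence $\|u^H-\varphi_i\|_\Omega\ge c\ge c'H^2\|f\|_\Omega$ for at least one $i$.
\end{remark}

\subsection{Classical finite elements and Poisson locking}
Let $\mathcal T_h$ be a shape regular triangulation of $\Omega$ that resolves $\Gamma_D$, with largest diameter $h\le1$. Let $V_h\subset V$ be the space of continuous piecewise affine functions. Applied directly to \eqref{weak}, this space needs a mesh that resolves $A$, and it may lock when $\lambda$ is large. Both defects can be cured by changing the material data alone. For the second one we cap $\lambda$, an idea taken from \cite{MMDL24}.

\begin{corollary}\label{fem}
Let $\rho:=(p-2)/(8p)$ and $\lambda_h:=\min\{\lambda,h^{-\rho/3}\}$. There are tensors $A_T\in\M(\alpha/2,2\beta)$, $T\in\mathcal T_h$, independent of the loads, such that the solution $u_h\in V_h$ of
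\[
\sum_{T\in\mathcal T_h}(A_T\eps(u_h),\eps(v))_T+\lambda_h(\nabla\cdot u_h,\nabla\cdot v)_\Omega=F(v),\qquad\forall v\in V_h,
\]
satisfies
\[
\|u-u_h\|_{L_2(\Omega)}+\|u-Ru_h\|_{H^1(\Omega)}\le Ch^{\gamma'}\|F\|.
\]
Here $R$ is the reconstruction for $A$, $\lambda_h$ and the dyadic $H\in(h^{1/2}/2,h^{1/2}]$. The exponent $\gamma'>0$ and the constant $C$ are independent of $h$, $\lambda$ and the variations of $A$; the constant also depends on the shape regularity.
\end{corollary}

\section{Localization}\label{sec:loc}

The effective tensor is constructed in each cell separately. Throughout this section the cell is rescaled to $D=(0,1)^d$, the form $\B_a$ is integrated over $D$, and constants depend only on $d$, $\alpha$, $\beta$ and $p$. We omit the target $\R^d$ from the notation for Sobolev spaces.

For a medium $a$ on $D$ and $g\in H^1(D)$, define
\[
\E_a(g):=\min_{v\in g+H^1_0(D)}\int_D a\eps(v):\eps(v)+\lambda\big(\nabla\cdot v-\av{\nabla\cdot g}_D\big)^2\dx,
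\]
and let $u^a_g$ be the minimizer. All competitors have the same mean divergence, so
\begin{equation}\label{energy}
\E_a(g)=\B_a(u^a_g,u^a_g)-\lambda\av{\nabla\cdot g}_D^2 .
\end{equation}
We call $u$ \emph{$a$-harmonic} in a cube $Q$ if $\B_a(u,v)=0$ for all $v\in H^1_0(Q)$. By \eqref{energy}, $u_g^a$ is $a$-harmonic in $D$.

\begin{theorem}\label{cell}
There is $\gamma_0>0$ with the following property. For every measurable $A:D\to\M(\alpha,\beta)$, every $\lambda\ge0$ and every $h=2^{-j}\le1$ there is $A_h:D\to\M(\alpha/2,2\beta)$, constant on each dyadic cube of side $h$, such that
\[
|\E_A(g)-\E_{A_h}(g)|\le Ch^{\gamma_0}\|\nabla g\|^2_{L_p(D)},\qquad\forall g\in W^{1,p}(D).
\]
\end{theorem}

The proof rests on four lemmas. We begin with some estimates that are used in all of them.

Let $\Hs$ be $H^1(D)$ modulo rigid motions, with the Hilbert norm $\|g\|:=\|\eps(g)\|_D$. The function $u_g^a-g^\circ\in H^1_0(D)$, with $g^\circ$ from \eqref{bog}, solves the problem of Lemma~\ref{meyers} with $F=0$ and $G=-a\eps(g^\circ)$. Therefore
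\begin{equation}\label{stab}
\|\eps(u^a_g)\|_D\le C\|g\|,\qquad \|\nabla u^a_g\|_{L_p(D)}\le C\|\nabla g\|_{L_p(D)}.
\end{equation}

Suppose that two media $a$ and $a'$ agree outside a measurable set $U$, and write $\E_a(\cdot,\cdot)$ for the symmetric bilinear form of $\E_a$. For $v\in H^1_0(D)$ and $g,g'\in\Hs$ we have
\begin{align*}
\B_{a'}(u^{a'}_g-u^a_g,v)&=\big((a-a')\eps(u^a_g),\eps(v)\big)_U,\\
(\E_{a'}-\E_a)(g,g')&=\big((a'-a)\eps(u^a_g),\eps(u^{a'}_{g'})\big)_U.
\end{align*}
Taking $v=u^{a'}_g-u^a_g$ in the first identity, and then using the second, we obtain
\begin{align}
\|\eps(u^{a'}_g)\|_U&\le C\|\eps(u^a_g)\|_U,\label{pert1}\\
|(\E_{a'}-\E_a)(g,g')|&\le C\|\eps(u^a_g)\|_U\|\eps(u^a_{g'})\|_U.\label{pert2}
\end{align}

Finally, let $u$ be $a$-harmonic in $Q$. Its stress is $\sigma:=a\eps(u)+\pi I$, where $\pi:=\lambda\nabla\cdot u$, and $(\sigma,\eps(v))_Q=0$ for $v\in H^1_0(Q)$. Choosing $v$ with divergence $\pi-\av\pi_Q$ gives
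\begin{equation}\label{pressure}
\|\pi-\av\pi_Q\|_Q\le C\|\eps(u)\|_Q .
\end{equation}

\subsection{Reduction to finitely many fields}
We write $tQ$ for the cube concentric with $Q$ whose side is $t$ times as long.

\begin{lemma}\label{dimension}
There is an integer $n=n(d,\alpha,\beta)$ with the following property. For every medium $a$ and every cube $Q$ with $2^jQ\subset D$, $j\ge0$, there is a subspace $W\subset\Hs$ of dimension $n$ such that
\[
\|\eps(u^a_g)\|_Q\le C2^{-(2d+2)j}\|g\|,\qquad\forall g\in W^\perp .
\]
\end{lemma}

\begin{proof}
For a cube $P\subset D$, the strains of the $a$-harmonic functions in $P$ form a closed subspace $X(P)$ of $L_2(P,\Sy)$. We estimate the singular values $1\ge s_1\ge s_2\ge\dots$ of the restriction map $X(2P)\to X(P)$.

Represent an element of $X(2P)$ as $\eps(v)$, where $\av v_{2P}=0$ and $\av{\nabla v}_{2P}$ is symmetric. Split $2P$ into $J^d$ equal cubes. Suppose that $v$ has mean zero on each of them and that $\av{\nabla\cdot v}_{2P}=0$. These are at most $dJ^d+1$ linear conditions. If $t$ is the side of $P$, the Poincar\'e and Korn inequalities and \eqref{pressure} give
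\[
\|v\|_{2P}\le CtJ^{-1}\|\eps(v)\|_{2P},\qquad\|\sigma\|_{2P}\le C\|\eps(v)\|_{2P}.
\]
Let $\zeta\in C_c^\infty(2P)$ satisfy $0\le\zeta\le1$, $\zeta=1$ on $P$ and $|\nabla\zeta|\le C/t$. Testing with $\zeta v$ yields
\[
\frac\alpha4\|\eps(v)\|_P^2\le(\zeta\sigma,\eps(v))_{2P}=-(\sigma,v\otimes\nabla\zeta)_{2P}\le CJ^{-1}\|\eps(v)\|^2_{2P}.
\]
Thus $s_{dJ^d+2}\le CJ^{-1/2}$ for all $J$. We may therefore fix $n$, independently of $P$, $a$ and $\lambda$, such that $(s_1\cdots s_n)^{1/n}\le2^{-(2d+2)}$.

The product of the $n$ largest singular values of a compact operator is the norm of its $n$-th exterior power, so it is submultiplicative. The restriction $X(2^jQ)\to X(Q)$ is a composition of $j$ maps as above. Hence its $n$-th singular value is at most $2^{-(2d+2)j}$. Together with \eqref{stab} this proves the lemma.
\end{proof}

\subsection{Flat cubes}
Fix a subspace $W\subset\Hs$ of dimension $n$ and a number $\tau\in(0,1]$. For a medium $a$ and $g\in W$, set $\xi_g:=(\eps(u^a_g),a\eps(u^a_g))$. To each cube $Q\subset D$ we assign two quadratic forms on $W$,
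\[
G_Q(g):=\av{|\xi_g|^2}_Q,\qquad
S_Q(g):=\tau\|g\|^2+G_Q(g)-\tfrac12|\av{\xi_g}_Q|^2,
\]
which we identify with matrices in an orthonormal basis. Note that
\begin{equation}\label{SG}
\tau+\tfrac12G_Q\le S_Q\le\tau+G_Q .
\end{equation}
The functional that steers the construction is
\[
Z_a(Q):=(\det S_Q)^{1/(4n)}(\tr S_Q)^{1/2}.
\]
It is monotone and homogeneous of degree $3/4$ in $S_Q$. By \eqref{SG} and \eqref{stab},
\begin{equation}\label{Zbounds}
Z_a(Q)\ge\tau^{1/4}(\tr S_Q)^{1/2}\ge\tau^{3/4},\qquad |Q|Z_a(Q)\le|Q|(\tr S_Q)^{3/4}\le C.
\end{equation}
By \eqref{SG} and \eqref{pert1}, there is $C_1\ge1$ such that
\begin{equation}\label{Zpert}
Z_{a'}(Q)\le C_1Z_a(Q)\qquad\text{if }a'=a\text{ outside }Q.
\end{equation}

Let $Q$ be partitioned into $\nu$ equal cubes $Q_i$. Then
\begin{equation}\label{Smean}
\frac1\nu\sum_iS_{Q_i}=S_Q-\Delta,\qquad
\Delta(g):=\frac1{2\nu}\sum_i|\av{\xi_g}_{Q_i}-\av{\xi_g}_Q|^2 .
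\end{equation}
Put $X_i:=S_Q^{-1/2}S_{Q_i}S_Q^{-1/2}$ and $y_i:=\tr S_{Q_i}/\tr S_Q$. The inequality between the geometric and the arithmetic mean gives
\[
\Big(\frac{Z_a(Q_i)}{Z_a(Q)}\Big)^{4/3}=(\det X_i)^{1/(3n)}y_i^{2/3}\le\frac{\tr X_i}{3n}+\frac23y_i .
\]
By \eqref{Smean}, the mean over $i$ of the right-hand side is at most one. With Jensen's inequality we conclude that
\begin{equation}\label{concave}
\frac1\nu\sum_iZ_a(Q_i)^{4/3}\le Z_a(Q)^{4/3},\qquad\frac1\nu\sum_iZ_a(Q_i)\le Z_a(Q).
\end{equation}

Given an integer $N\ge2$ and $\kappa\in(0,1)$, we call $Q$ \emph{flat} for $a$ if its partition into $N^d$ equal cubes satisfies
\begin{equation}\label{flat}
N^{-d}\sum_iZ_a(Q_i)>(1-\kappa)Z_a(Q).
\end{equation}
On the boundary of a flat cube, the displacement and the traction are close to those of a homogeneous state.

\begin{lemma}\label{flatlemma}
For every $\theta>0$ there are a power of two $N$ and a number $\kappa$, depending only on $\theta$, $d$, $\alpha$ and $\beta$, with the following property. Let $Q$ be flat for $a$, and let $g\in W$ satisfy $S_Q(g)=1$. Let $u:=u^a_g$ have the stress $\sigma$, and let $E:=\av{\eps(u)}_Q$. Then there is $w\in u+H^1_0(Q)$ with
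\begin{equation}\label{flat-a}
\nabla\cdot w=\tr E,\qquad\|\eps(w)-E\|_Q\le\theta|Q|^{1/2},
\end{equation}
and
\begin{equation}\label{flat-b}
|(\sigma-\av\sigma_Q,\eps(\varphi))_Q|\le\theta|Q|^{1/2}\|\eps(\varphi)\|_Q,\qquad\forall\varphi\in H^1(Q).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1.} We show that for each $N$ there is $\kappa$ such that flatness implies, for $\xi:=\xi_g$ and all $i$,
\begin{equation}\label{equi}
\av{|\xi|^2}_{Q_i}\le4,\qquad|\av\xi_{Q_i}-\av\xi_Q|\le1/N .
\end{equation}
The ratio $z_i:=Z_a(Q_i)/Z_a(Q)$ is a weighted geometric mean of the following numbers: the eigenvalues of $X_i$, each with weight $1/(4n)$, the number $y_i$ with weight $1/2$, and the number $1$ with weight $1/4$. Let $m_i\ge z_i$ be the corresponding arithmetic mean. By \eqref{Smean},
\[
N^{-d}\sum_im_i\le1-\frac{\tr(S_Q^{-1}\Delta)}{4n}.
\]
Hence \eqref{flat} gives $\tr(S_Q^{-1}\Delta)<4n\kappa$ and $m_i-z_i<N^d\kappa$.

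The first of these bounds implies $\Delta(g)\le4n\kappa$, and so the second estimate in \eqref{equi} for small $\kappa$. The numbers that enter $m_i$ lie in $[0,N^d]$, and the two means agree only if all of them equal $1$. By compactness, $X_i\le2$ for small $\kappa$. Then $G_{Q_i}(g)\le2S_{Q_i}(g)\le4$, which is the first estimate in \eqref{equi}.

\emph{Step 2.} We show that \eqref{equi} implies \eqref{flat-a} and \eqref{flat-b} if $N$ is large. By scaling, let $|Q|=1$. It suffices to consider an arbitrary sequence of media, parameters $\lambda$ and harmonic functions $u$ that satisfy \eqref{equi} with $N\to\infty$, and to prove that the two estimates hold with $\theta\to0$. We suppress the index of the sequence.

By \eqref{equi}, $\xi-\av\xi_Q\rightharpoonup0$ in $L_2(Q)$. For fixed $t>0$, let $\zeta\in C^\infty_c(Q)$ satisfy $0\le\zeta\le1$ and $\zeta=1$ at distance at least $t$ from $\partial Q$. The first estimate in \eqref{equi} gives
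\begin{equation}\label{layer}
\limsup\|(1-\zeta)(\xi-\av\xi_Q)\|_Q\le Ct^{1/2}.
\end{equation}

Let $v$ be the function $u-Ex$ minus the rigid motion that makes $\av v_Q=0$ and $\av{\nabla v}_Q$ symmetric. Then $\eps(v)=\eps(u)-E\rightharpoonup0$, so $v\to0$ in $L_2(Q)$ by the theorems of Korn and Rellich. The function $\tilde w:=u-\zeta v$ satisfies
\[
\eps(\tilde w)-E=(1-\zeta)(\eps(u)-E)-\sym(v\otimes\nabla\zeta).
\]
By \eqref{layer} and \eqref{bog}, the function $w:=\tilde w^\circ\in u+H^1_0(Q)$ has divergence $\tr E$ and satisfies $\limsup\|\eps(w)-E\|_Q\le Ct^{1/2}$. Since $t$ is arbitrary, this proves \eqref{flat-a}.

Next, write $\tilde\sigma:=\sigma-\av\sigma_Q=\tilde s+\tilde\pi I$, where $\tilde s$ and $\tilde\pi$ are $a\eps(u)$ and $\pi$ minus their means. We know that $\tilde s\rightharpoonup0$, and $\tilde\pi$ is bounded by \eqref{pressure}. For each fixed $\psi\in H^1_0(Q)$ we have $(\tilde\pi,\nabla\cdot\psi)_Q=-(\tilde s,\eps(\psi))_Q\to0$. Hence $\tilde\pi\rightharpoonup0$ and $\tilde\sigma\rightharpoonup0$.

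Take any sequence $\varphi$ with $\|\eps(\varphi)\|_Q\le1$. The number $(\tilde\sigma,\eps(\varphi))_Q$ does not change if we add to $\varphi$ a rigid motion or a function in $H^1_0(Q)$. By \eqref{bog} and Korn's inequality, we may therefore assume that $\varphi$ is bounded in $H^1(Q)$ and that $\nabla\cdot\varphi$ is constant. Since $(\tilde\sigma,\eps(\zeta\varphi))_Q=0$,
\[
(\tilde\sigma,\eps(\varphi))_Q=((1-\zeta)\tilde s,\eps(\varphi))_Q+(\nabla\cdot\varphi)\,(\tilde\pi,1-\zeta)_Q-(\tilde\sigma,\varphi\otimes\nabla\zeta)_Q .
\]
The last two terms tend to zero, because $\tilde\pi$ and $\tilde\sigma$ tend to zero weakly and the sequence $\varphi$ is precompact in $L_2(Q)$. The first term is bounded by $Ct^{1/2}$ in the limit, by \eqref{layer}. This proves \eqref{flat-b}.
\end{proof}

\subsection{Neutral inclusions}
On a flat cube, the medium can be replaced by a constant tensor with almost no effect on the energies of the fields from $W$. The point of the next lemma is that the energy error is a power of $\tau$, although $\theta$ is a fixed number.

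\begin{lemma}\label{replace}
There are $\theta_0>0$ and $C_0$, depending only on $d$, $\alpha$ and $\beta$, with the following property. Let $\theta\le\theta_0$, let $a$ take values in $\M(\alpha/2,2\beta)$, and let $Q$ be flat for $a$, with $N$ and $\kappa$ from Lemma~\ref{flatlemma}. Then there is a constant tensor $b\in\M(\alpha/4,4\beta)$ with
\begin{equation}\label{drift}
b\le\av a_Q+C_0\theta,\qquad b^{-1}\le\av{a^{-1}}_Q+C_0\theta,
\end{equation}
such that the medium $a'$ that equals $b$ on $Q$ and $a$ elsewhere satisfies
\begin{equation}\label{neutral}
|\E_{a'}(g)-\E_a(g)|\le C\tau^{1/4}|Q|Z_a(Q)\|g\|^2,\qquad\forall g\in W.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the apparent tensor.} Define the tensor $b_0$ by
\[
b_0E:E:=\min_{v\in H^1_0(Q)}\big\langle a(E+\eps(v)):(E+\eps(v))+\lambda(\nabla\cdot v)^2\big\rangle_Q,\qquad E\in\Sy,
\]
and let $v_E$ be the minimizer. The Euler--Lagrange equation gives $b_0E=\av{a(E+\eps(v_E))}_Q$. We get an upper bound for $b_0$ by taking $v=0$. We get a lower bound by dropping the term with $\lambda$ and minimizing over all fields with mean $E$. Thus
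\begin{equation}\label{voigt}
\av{a^{-1}}_Q^{-1}\le b_0\le\av a_Q .
\end{equation}

Split $W=W_1\oplus W_0$ into the spectral subspaces of $G_Q$ with eigenvalues at least $\tau$ and less than $\tau$. Let $g\in W_1$ satisfy $S_Q(g)=1$, and let $u$, $\sigma$, $E$ and $w$ be as in Lemma~\ref{flatlemma}. Set $\Sigma:=\av{a\eps(u)}_Q$. Since $\nabla\cdot w$ is constant, $u-w\in H^1_0(Q)$ solves the same equation as $v_E$, with $\eps(w)$ in place of $E$. By \eqref{flat-a}, $\|\eps(u)-E-\eps(v_E)\|_Q\le C\theta|Q|^{1/2}$, and hence
\begin{equation}\label{flux}
|\Sigma-b_0E|\le C\theta .
\end{equation}
Testing with $u-w$ and using \eqref{flat-a} and \eqref{flux}, we also find
\begin{equation}\label{hill}
\av{\sigma:\eps(u)}_Q=\av{\sigma:\eps(w)}_Q=b_0E:E+\lambda(\tr E)^2+O(\theta).
\end{equation}

On $W_1$ we have $S_Q\le2G_Q$, so $\av{a\eps(u):\eps(u)}_Q\ge c$. Moreover, $\av{(\nabla\cdot u)^2}_Q\ge(\tr E)^2$. Thus \eqref{hill} implies $|E|\ge c$ if $\theta_0$ is small. Writing $E_g$ for the mean strain, we conclude that $g\mapsto E_g$ is a bijection from $W_1$ onto a subspace $Y\subset\Sy$, and that $S_Q(g)\le C|E_g|^2$ on $W_1$.

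\emph{Step 2: expansion of the energy.} Let $b=b_0+k$ for a tensor $k$ with $|k|\le\alpha/4$. Let $a'$ be the corresponding medium and $u':=u^{a'}_g$. Extend $w$ by $u$ outside $Q$. By \eqref{flat-a} and \eqref{hill},
\[
\B_{a'}(w,w)-\B_a(u,u)=|Q|\big(kE:E+O(\theta)\big).
\]
Since $\av\sigma_Q=\Sigma+\lambda(\tr E)I$, we have for $\varphi\in H^1_0(D)$
\[
\B_{a'}(w,\varphi)=\B_{a'}(w,\varphi)-\B_a(u,\varphi)
=(b\eps(w)-\Sigma,\eps(\varphi))_Q-(\sigma-\av\sigma_Q,\eps(\varphi))_Q .
\]
By \eqref{flat-a}, \eqref{flux} and \eqref{flat-b}, this is at most $C(|k|+\theta)|Q|^{1/2}\|\eps(\varphi)\|_Q$ in modulus. The choice $\varphi=w-u'$ gives
\[
\B_{a'}(w,w)-\B_{a'}(u',u')=\B_{a'}(w-u',w-u')\le C(|k|+\theta)^2|Q|.
\]
By \eqref{energy} and homogeneity, there is $C_2$ such that
\begin{equation}\label{expansion}
\big||Q|^{-1}(\E_{a'}-\E_a)(g)-kE_g:E_g\big|\le C_2(\theta+|k|^2)|E_g|^2,\qquad\forall g\in W_1.
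\end{equation}

\emph{Step 3: the correction.} Let $k$ range over the symmetric maps on $Y$, extended by zero on $Y^\perp$. Define a symmetric map $M(k)$ on $Y$ by
\[
M(k)E_g:E_g=|Q|^{-1}(\E_{a'}-\E_a)(g),\qquad g\in W_1.
\]
It depends continuously on $k$. By \eqref{expansion}, the map $k\mapsto k-M(k)$ sends the ball $|k|\le2C_2\theta$ into itself if $\theta_0$ is small. Brouwer's theorem provides $k$ in this ball with $M(k)=0$. If $W_1=\{0\}$, we take $k=0$. Now \eqref{drift} follows from \eqref{voigt}.

For this $k$, the form $\E_{a'}-\E_a$ vanishes on $W_1\times W_1$. Write $g\in W$ as $g_1+g_0$ with $g_i\in W_i$. Then $G_Q(g_0)\le\tau\|g\|^2$ and $G_Q(g_1)\le2\tr S_Q\|g\|^2$. Since $\tau\le\tr S_Q$, the bound \eqref{pert2} gives
\[
|\E_{a'}(g)-\E_a(g)|\le C|Q|\tau^{1/2}(\tr S_Q)^{1/2}\|g\|^2 .
\]
This implies \eqref{neutral}, by \eqref{Zbounds}.
\end{proof}

\subsection{Order of the replacements}
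A replacement can destroy the flatness of other cubes, and repeated replacements at one place can accumulate the terms $C_0\theta$ in \eqref{drift}. The following procedure controls both effects.

We fix its parameters in order. First choose $\eta\in(0,1/2)$ and then $\theta\le\theta_0$ such that
\begin{equation}\label{param1}
4C_1(2\eta)^{1/4}\le\tfrac14,\qquad C_0\theta(1+\eta^{-1})\le\min\{\beta,\alpha^{-1}\}.
\end{equation}
Take $N$ and $\kappa$ from Lemma~\ref{flatlemma}. Finally, choose an integer $K\ge1$ with
\begin{equation}\label{param2}
C_1\eta^{-1}(1-\kappa)^K\le\tfrac14 .
\end{equation}
All these numbers depend only on $d$, $\alpha$ and $\beta$.

\begin{lemma}\label{recursion}
Let $Q_0\subset D$ be a dyadic cube of side $r$, and let $m\ge0$ be an integer. Let $a$ take values in $\M(\alpha/2,2\beta)$ on $D$ and in $\M(\alpha,\beta)$ on $Q_0$. Then there are a medium $a':D\to\M(\alpha/2,2\beta)$, equal to $a$ outside $Q_0$, and a union $U\subset Q_0$ of dyadic cubes of side $rN^{-Km}$, such that $a'$ is constant on each cube of this size in $Q_0\setminus U$, and
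\[
|U|\le C2^{-m}\tau^{-3/4},\qquad|\E_{a'}(g)-\E_a(g)|\le C\tau^{1/4}\|g\|^2,\quad\forall g\in W.
\]
\end{lemma}

\begin{proof}
Repeated subdivision of $Q_0$ into $N^d$ equal cubes produces a tree. For a cube $Q$ in this tree, the cubes $K$ levels below $Q$ are its \emph{blocks}. The cubes $0,1,\dots,K-1$ levels below $Q$ are its \emph{candidates}.

We define a recursive procedure $\mathsf{Up}(Q,i)$, which modifies a current medium inside $Q$. If $i=0$, it does nothing. If $i\ge1$, it declares all blocks of $Q$ open and repeats the following until none is open.
\begin{enumerate}[label=(\alph*)]
\item\label{stepa} If some candidate $Q'$ is flat for the current medium, and the open blocks in $Q'$ have volume at least $\eta|Q'|$, replace the medium on $Q'$ according to Lemma~\ref{replace} and close all blocks in $Q'$.
\item\label{stepb} Otherwise, choose an open block $P$ for which the current value of $Z(P)$ is smallest, close it, and run $\mathsf{Up}(P,i-1)$.
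\end{enumerate}
Each step closes a block, so the procedure terminates. Let $a'$ be the result of $\mathsf{Up}(Q_0,m)$, starting from $a$.

\emph{Step 1: ellipticity.} Call a point \emph{untouched} if it lies in no cube that has been replaced so far. By induction, $Q$ is untouched when a call $\mathsf{Up}(Q,i)$ begins, and open blocks are always untouched. Hence a replacement on $Q'$ touches a set of volume at least $\eta|Q'|$ for the first time.

Consider a cube $Q'$ that is about to be replaced. It contains untouched points, and two cubes of the tree are nested or disjoint. So all previously replaced cubes that meet $Q'$ are contained in $Q'$, and the sum of their volumes is at most $|Q'|/\eta$. By \eqref{drift}, a replacement on $Q''\subset Q'$ increases the integrals over $Q'$ of the medium and of its inverse by at most $C_0\theta|Q''|$. Initially the medium took values in $\M(\alpha,\beta)$ on $Q'$. By \eqref{drift} and \eqref{param1}, the new tensor satisfies
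\[
b\le\beta+C_0\theta(1+\eta^{-1})\le2\beta,\qquad b^{-1}\le\alpha^{-1}+C_0\theta(1+\eta^{-1})\le2\alpha^{-1}.
\]
By induction, the current medium always takes values in $\M(\alpha/2,2\beta)$, and Lemma~\ref{replace} is always applicable.

\emph{Step 2: decay of the weights.} The \emph{weight} of a call $\mathsf{Up}(Q,i)$ is $\omega:=|Q|Z(Q)$, evaluated for the medium at the beginning of the call. During the call the medium changes only in $Q$, so \eqref{Zpert} gives
\begin{equation}\label{during}
|Q|Z(Q)\le C_1\omega
\end{equation}
at all times. We claim that the weights of the calls made directly by $\mathsf{Up}(Q,i)$ add up to at most $\omega/2$.

Consider a moment at which \ref{stepb} is executed. All values of $Z$ refer to the medium at that moment. Let $\varrho$ be the fraction of the blocks that are open, and let $P$ be the chosen block. By the first inequality in \eqref{concave},
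\begin{equation}\label{crude}
Z(P)\le\varrho^{-3/4}Z(Q).
\end{equation}

If $\varrho\ge2\eta$, there is a better bound. Call a candidate \emph{sparse} if the open blocks fill less than the fraction $\eta$ of it. The maximal sparse candidates are disjoint, so the open blocks in them have volume at most $\eta|Q|$. Let $\mathcal P$ be the family of the remaining open blocks. Its volume is at least $\eta|Q|$. Since \ref{stepa} does not apply, no candidate that contains a block of $\mathcal P$ is flat. Applying the negation of \eqref{flat} on each of the $K$ levels, we get
\[
\sum_{P'\in\mathcal P}|P'|Z(P')\le(1-\kappa)^K|Q|Z(Q).
\]
By the choice of $P$ it follows that
\begin{equation}\label{fine}
Z(P)\le\eta^{-1}(1-\kappa)^KZ(Q).
\end{equation}

Each block has volume $|Q|/\nu$, where $\nu=N^{dK}$. At different executions of \ref{stepb} in this call, $\varrho$ takes different values among $1/\nu,2/\nu,\dots,1$. We use \eqref{fine} for $\varrho\ge2\eta$ and \eqref{crude} for $\varrho<2\eta$. With \eqref{during}, \eqref{param1} and \eqref{param2}, the sum of the weights is at most
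\[
C_1\omega\Big(\eta^{-1}(1-\kappa)^K+\int_0^{2\eta}\varrho^{-3/4}\,\mathrm d\varrho\Big)\le\frac\omega2 .
\]

\emph{Step 3: conclusion.} The first call has weight at most $C$, by \eqref{Zbounds}. By Step~2, the calls with second argument $m-i$ have total weight at most $C2^{-i}$.

Let $U$ be the union of the cubes $Q$ for which $\mathsf{Up}(Q,0)$ was called. Since $Z\ge\tau^{3/4}$, we have $|U|\le C2^{-m}\tau^{-3/4}$. The set $Q_0\setminus U$ is covered by replaced cubes. These are dyadic with side at least $rN^{-Km}$, and $a'$ is constant on each maximal one.

A call of weight $\omega$ executes \ref{stepa} at most $\nu$ times. Each time, $|Q'|Z(Q')\le|Q|Z(Q)\le C_1\omega$ by \eqref{concave} and \eqref{during}. The weights of all calls have a bounded sum, so summing \eqref{neutral} over all replacements proves the energy estimate.
\end{proof}

We now combine the lemmas.

\begin{proof}[Proof of Theorem~\ref{cell}]
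Set $L:=1+(4d+4)K\log_2N$. Let $r$ be the smallest number of the form $2^{-i}$ with $r^L\ge h$, so that $r<2h^{1/L}$. Put
\[
\tau:=r^{4d+4},\qquad m:=(4d+4)\log_2(1/r).
\]
Then $rN^{-Km}=r^L\ge h$ and $2^{-m}\tau^{-3/4}=\tau^{1/4}=r^{d+1}$.

Starting from the medium $A$, we treat one after the other the dyadic cubes $Q_0$ of side $r$ whose distance from $\partial D$ is at least $r^{1/2}$. Let $a$ be the current medium when the turn of $Q_0$ comes. It equals $A$ on $Q_0$. We have $2^jQ_0\subset D$ for some $j$ with $2^j\ge r^{-1/2}/2$. By Lemma~\ref{dimension} there is a space $W$ of dimension $n$ with
\begin{equation}\label{tail}
\|\eps(u^a_g)\|_{Q_0}\le Cr^{d+1}\|g\|,\qquad\forall g\in W^\perp .
\end{equation}
Apply Lemma~\ref{recursion} with this $W$, and let the resulting $a'$ be the new current medium. The form $\E_{a'}-\E_a$ has norm at most $Cr^{d+1}$ on $W\times W$ by that lemma. The same bound holds on $W^\perp\times\Hs$ by \eqref{pert2}, \eqref{tail} and \eqref{stab}. It therefore holds on $\Hs\times\Hs$.

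There are at most $r^{-d}$ cubes $Q_0$. Hence the final medium $\bar a$ satisfies
\[
|\E_{\bar a}(g)-\E_A(g)|\le Cr\|g\|^2,\qquad\forall g\in\Hs.
\]
Let $U_*$ be the union of the untreated cubes of side $r$ and of all the sets $U$ from Lemma~\ref{recursion}. Then $|U_*|\le Cr^{1/2}$. Define $A_h:=\alpha$ on $U_*$ and $A_h:=\bar a$ elsewhere. This field is constant on the dyadic cubes of side $r^L$, and so on those of side $h$. By \eqref{pert2}, H\"older's inequality and \eqref{stab},
\[
|\E_{A_h}(g)-\E_{\bar a}(g)|\le C\|\eps(u^{\bar a}_g)\|^2_{U_*}\le C|U_*|^{1-2/p}\|\nabla g\|^2_{L_p(D)}.
\]
The theorem follows with $\gamma_0=(1-2/p)/(2L)$.
\end{proof}

Note that the construction of $A_h$ does not involve $p$, and hence does not involve $\Omega$ or $\Gamma_D$.

\section{Error estimates}\label{sec:error}

We return to the domain $\Omega$. For a cell $D$, we write $\E^D_a$ for the energy of Section~\ref{sec:loc} with integration over $D$.

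\begin{proof}[Proof of Theorem~\ref{main}]
On each cell we define $A_H$ by Theorem~\ref{cell}, rescaled, with $h=H/\ell\le H^{1/2}$. On the remaining set $\Omega_0$, which has measure at most $C\ell$, we put $A_H:=\alpha$. For $v\in V\cap W^{1,p}(\Omega,\R^d)$, scaling and H\"older's inequality give
\[
\sum_D|\E^D_A(v)-\E^D_{A_H}(v)|\le CH^{\gamma_0/2}\sum_D|D|^{1-2/p}\|\nabla v\|^2_{L_p(D)}\le CH^{\gamma_0/2}\|\nabla v\|^2_{L_p(\Omega)},
\]
and $\|\nabla v\|^2_{\Omega_0}\le C\ell^{1-2/p}\|\nabla v\|^2_{L_p(\Omega)}$. Set $\delta:=H^{\gamma_0/2}+\ell^{1-2/p}$.

By \eqref{energy}, the contribution of a cell $D$ to $\B_A(R_Av,R_Av)$ is
\[
\E^D_A(v)+\lambda|D|\av{\nabla\cdot v}_D^2 .
\]
Its contribution to $\B_{A_H}(v,v)$ is at least the same expression with $A_H$ in place of $A$. On $\Omega_0$ the terms with $\lambda$ also agree. Therefore
\begin{equation}\label{compare}
\B_A(R_Av,R_Av)\le\B_{A_H}(v,v)+C\delta\|\nabla v\|^2_{L_p(\Omega)}.
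\end{equation}
The difference $R_Av-v$ vanishes on the boundaries of all cells and on $\partial\Omega$. By \eqref{stab} and the inequalities of Korn and Friedrichs,
\begin{equation}\label{Rstab}
\|\nabla R_Av\|_\Omega\le C\|\nabla v\|_\Omega,\qquad\|R_Av-v\|_\Omega\le C\ell\|\nabla v\|_\Omega,\qquad v\in V.
\end{equation}
The bounds \eqref{compare} and \eqref{Rstab} remain true if $A$ and $A_H$ are interchanged.

Let $J_a(v):=\B_a(v,v)-2F(v)$, so that $u$ minimizes $J_A$ and $u^H$ minimizes $J_{A_H}$. By Lemma~\ref{meyers}, both $\nabla u$ and $\nabla u^H$ are bounded in $L_p(\Omega)$ by $C\|F\|$. Using \eqref{compare} and \eqref{Rstab} twice, we get
\begin{align*}
J_A(R_Au^H)&\le J_{A_H}(u^H)+C\delta\|F\|^2\\
&\le J_{A_H}(R_{A_H}u)+C\delta\|F\|^2\le J_A(u)+C\delta\|F\|^2 .
\end{align*}
Consequently,
\[
c\|u-R_Au^H\|^2_{H^1(\Omega)}\le\B_A(u-R_Au^H,u-R_Au^H)=J_A(R_Au^H)-J_A(u)\le C\delta\|F\|^2 .
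\]
The $L_2$-estimate follows from this and \eqref{Rstab}. Thus \eqref{main-est} holds with $\gamma=\frac14\min\{\gamma_0,1-2/p\}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{fem}]
Let $u'$ solve \eqref{weak} with $\lambda_h$ in place of $\lambda$. By Lemma~\ref{meyers}, $\|u-u'\|_{H^1(\Omega)}\le Ch^{\rho/3}\|F\|$. Apply Theorem~\ref{main} to $A$ and $\lambda_h$, with the dyadic $H\in(h^{1/2}/2,h^{1/2}]$, and put $A_T:=\av{A_H}_T$. Strains of functions in $V_h$ are constant on each element. Hence $u_h$ is the Galerkin approximation of $u^H$.

Let $t:=h^{3/4}$. Let $\Omega_t$ be the set of points of $\Omega$ at distance more than $t$ from $\partial\Omega$ and from the faces of the dyadic grid of size $H$. Interior regularity for systems with constant coefficients gives
\[
\|\nabla^2u^H\|_{\Omega_t}\le C(1+\lambda_h)t^{-1}\|F\|.
\]
Let $I_h$ be the Scott--Zhang interpolation \cite{SZ90}. We use its approximation property on the elements whose neighborhood lies in $\Omega_t$, and its $H^1$-stability on all other elements. The neighborhoods of the latter cover a set of measure at most $Ct/H\le Ch^{1/4}$. With Lemma~\ref{meyers} we obtain
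\[
\|\nabla(u^H-I_hu^H)\|_\Omega\le C\Big((1+\lambda_h)\frac ht+h^{\frac14(\frac12-\frac1p)}\Big)\|F\|\le C(1+\lambda_h)h^\rho\|F\|.
\]
By C\'ea's lemma,
\[
\|\nabla(u^H-u_h)\|_\Omega\le C(1+\lambda_h)^{3/2}h^\rho\|F\|\le Ch^{\rho/2}\|F\|.
\]
The corollary follows from \eqref{main-est} for $u'$ and from \eqref{Rstab}, with $\gamma'=\min\{\gamma/2,\rho/3\}$.
\end{proof}

\begin{remark}
For any $s\in(0,\alpha)$, the class $\M(\alpha/2,2\beta)$ can be replaced by $\M(\alpha-s,\beta+s)$. It suffices to take $\theta$ smaller in \eqref{param1}, and then $\gamma$ depends on $s$. With $\nabla$ in place of $\eps$ and $\lambda=0$, the same proofs apply to symmetric scalar diffusion equations in any dimension.
\end{remark}

\begin{remark}
The exponent $\gamma$ obtained here is small and not explicit, and it depends on the contrast $\beta/\alpha$. Its optimal value, which is at most $2$ by Remark~\ref{sharp}, is left open. The construction requires fine-scale solutions in each cell, and we make no claim about its computational cost. The estimates are uniform in the constant $\lambda$, while spatial variations of the bulk modulus count towards $\beta$.
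\end{remark}

\end{document}
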